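\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\tq}{\mathsf{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[subsection]
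\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title[Number fields ramified at one prime]{Number fields ramified at one prime: realising the local Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $p\ge 11$ is prime, then every finite extension of $\Q_p$ is a completion of a number field unramified outside $p$ and $\infty$. Equivalently, $\Gal(\Qpbar/\Q_p)$ injects into the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$. For these primes, this answers a question of Greenberg in the case left open by Chenevier and Clozel, whose theorem needs a second ramified prime. Our fields are cut out by local systems on $\PP^1-\{0,1,\infty\}$ at cyclotomic points, and we control them by counting points modulo $p$.
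\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

\subsection{}
Let $S$ be a finite set of primes, and let $\Q_S$ be the maximal extension of $\Q$ unramified outside $S$ and $\infty$. If $p\in S$, an embedding $\Q_S\hookrightarrow\Qpbar$ gives a homomorphism
\[\Gal(\Qpbar/\Q_p)\longrightarrow\Gal(\Q_S/\Q).\]
No condition has been imposed at $p$, so one may hope that this map is injective, or equivalently that $\Q_S$ is dense in $\Qpbar$. Greenberg asked whether this is so, following a question of Milne about the order of $\Gal(\Q_S/\Q)$ (see Chapter I of \cite{Milne} and the introduction to \cite{Ch}). Although the local group is prosolvable, there is no evident proof by induction using class field theory, because the obstructions coming from units force one to enlarge $S$ at each step.

Chenevier \cite{Ch} proved injectivity when $S$ contains a second prime satisfying some congruence conditions, and Chenevier and Clozel \cite{CC} proved it whenever $\#S\ge 2$. They construct automorphic representations with prescribed inertial type at $p$, and read off extensions of $\Q_p$ from the associated $l$-adic Galois representations, where $l\ne p$ is another prime in $S$. The case $S=\{p\}$, which implies all of the others, has remained open. It is noted in the introduction to \cite{CC} that even strengthened forms of the automorphic results do not appear to reach it. One would have to take $l=p$, and the field cut out by a potentially semistable representation need not contain the field cut out by its inertial type.

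Something is known for a single prime. There are results of Kuz'min on decomposition groups in maximal pro-$p$ extensions (see Chapter X of \cite{NSW}), and there are constructions of $p$-adic representations of $\Gal(\Q_{\{p\}}/\Q)$ with large image (see \cite{Maire} and \cite{Ray}). In both cases the Galois groups are virtually pro-$p$, so they see only a finite quotient of tame inertia.

In this paper we prove that \emph{the map is injective for $S=\{p\}$ and every prime $p\ge 11$} (Theorem \ref{thm:main}). We prove nothing for $p=2,3,5,7$; see Remark \ref{rem:small}.

Here is an outline of the proof. Let $M$ be $\PP^1-\{0,1,\infty\}$ over $\Z$, with coordinate $t$. The points $t_n=1-\zeta_{p^n}$ are integral points of $M[1/p]$, so the fibre at $t_n$ of a finite \'etale cover of $M[1/p]$ is unramified outside $p$. For covers whose group is a $p$-group, fields of this kind were studied by Anderson and Ihara \cite{AI}. As $n$ grows, $t_n$ tends to the Gauss point of the $p$-adic line. By the theory of the field of norms, it will therefore be enough to show that, for every separable polynomial map $z\mapsto F(z)$ over $\F_p$, the equation $F(z)=t$ can be solved in the residue field at the Gauss point of some such cover.

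We do not write down these covers. Instead, we detect them through Frobenius traces. Take a family of varieties over $M$ whose cohomology has good reduction at every prime. Its number of points in characteristic $p$ is governed, $p$-adically, by the unit eigenvalues of Frobenius, and these can be seen in its $p$-adic \'etale cohomology, which is a local system on $M[1/p]$. So it suffices to find a family whose point count imitates, modulo a large power of $p$, the number of solutions of $F(z)=t$.

Suppose that we have one family whose trace function is congruent to the norm of $H(t)$, for a non-zero polynomial $H\in\F_p[t]$ with a root $\alpha\ne 0,1$. Taking tensor powers, we can imitate the condition $H(t)=0$. By pulling back to the moduli spaces of points on $\PP^1$ and summing over fibres, we can then count configurations of points in which certain cross-ratios are roots of $H$. These operations preserve good reduction. In the spirit of von Staudt's constructions, and of their use in point counting by Belkale and Brosnan \cite{BB}, such configurations can encode any polynomial $F$.

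Most of the work lies in finding the first family. The Legendre family has the right kind of trace function, but it has bad reduction at $2$. We use instead the family of all genus one double covers of $\PP^1$ with marked points above $0,1,\infty,t$, with coefficients in $\Sym^{10}$ of the first cohomology of the cover. After one blow-up, the only obstruction to good reduction lies at the supersingular curve in characteristic $2$. The obstruction vanishes, because the automorphism group of that curve has no invariants in $\Sym^{10}$. This is the same fact as the absence of newforms of weight $12$ and level $2$.

The paper is organised as follows. Section \ref{sec:good} sets up the formalism of families with good reduction, and relates their traces to their $p$-adic monodromy. In section \ref{sec:family} we construct the basic family. In section \ref{sec:count} we compute its traces modulo $p$, and show that the resulting polynomial $H$ has a root other than $0$ and $1$; this is where we need $p\ge 11$. Section \ref{sec:cross} contains the construction with cross-ratios, and the main results are deduced in section \ref{sec:main}.

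\subsection{Notation}
Throughout, $p\ge 11$ is a prime and $q=p^r$. The absolute Galois group of a field $K$ is denoted $G_K$, and Frobenius elements are geometric. We fix an embedding $\overline{\Q}\hookrightarrow\Qpbar$ and a compatible system $(\zeta_{p^n})$ of primitive $p^n$-th roots of unity. We write $\chi$ for the quadratic character of $\F_q$, with $\chi(0)=0$, and $\Nm:\F_q\to\F_p$ for the norm.

For $n\ge 0$, let $M_n\subset\A^n_\Z$ be the open subscheme on which $0,1,z_1,\dots,z_n$ are pairwise distinct. We put $M=M_1$ and call its coordinate $t$. If $a,b,c,d$ are distinct points of a projective line, then $\crs(a,b,c,d)$ is the image of $d$ under the isomorphism with $\PP^1$ taking $a,b,c$ to $0,1,\infty$. Any four of $0,1,\infty,z_1,\dots,z_n$ thus define a morphism $M_n\to M$.

\section{Families with good reduction everywhere.}\label{sec:good}

\subsection{Good classes}
We begin by recalling two known results. The first is a standard consequence of Abhyankar's lemma; see Expos\'e XIII of \cite{SGA1}, and the appendix to \emph{Th\'eor\`emes de finitude} in \cite{SGA45}. Tameness along $D$ is automatic, because the generic points of $D$ have characteristic zero.

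\begin{lem}\label{lem:tame}
Let $\lambda$ be a prime, $B$ a smooth $\Z[1/\lambda]$-scheme, $C\to B$ a smooth curve, and $D\subset C$ a divisor which is finite \'etale over $B$. Then the extension by zero of a lisse $\Q_\lambda$-sheaf on $C-D$ is locally acyclic over $B$. In particular, if $C\to B$ is proper, its higher direct images are lisse.
\end{lem}

The second is due to Ochiai (Theorems B and D of \cite{Och}). If $K/\Q_p$ is finite and $W$ is a de Rham representation of $G_K$, we let the Weil group $W_K$ act linearly on $D_{\mathrm{pst}}(W)$ in the usual way.

\begin{thm}[Ochiai]\label{thm:ochiai}
Let $X$ be a smooth proper variety over a finite extension $K$ of $\Q_p$, let $\lambda\ne p$ be a prime, and let $w\in W_K$ lift a non-negative power of Frobenius. Then
\[\sum_i(-1)^i\tr\bigl(w\mid H^i(X_{\overline K},\Q_\lambda)\bigr)
=\sum_i(-1)^i\tr\bigl(w\mid D_{\mathrm{pst}}H^i(X_{\overline K},\Q_p)\bigr),\]
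and both sides are rational integers.
\end{thm}

Let $K_0(\Var/M_{n,\Q})$ be the Grothendieck ring of varieties over $M_{n,\Q}$. For each prime $\lambda$, sending $f:X\to M_{n,\Q}$ to $\sum(-1)^i[R^if_!\Q_\lambda]$ defines a ring homomorphism $e_\lambda$ to the Grothendieck ring of constructible $\Q_\lambda$-sheaves. It commutes with pullback and with pushforward with compact supports.

\begin{defn}
A class $\xi\in K_0(\Var/M_{n,\Q})$ is \emph{good} if, for every odd prime $\lambda$, the class $e_\lambda(\xi)$ is the restriction of a virtual lisse $\Q_\lambda$-sheaf $V_\lambda(\xi)$ on $M_n[1/\lambda]$. In this case, for $x\in M_n(\F_q)$, we write $\Tr_\xi(x,\F_q)$ for the trace of the Frobenius of $\F_q$ on the stalk of $V_3(\xi)$ at $x$.
\end{defn}

Since $M_n[1/\lambda]$ is normal, $V_\lambda(\xi)$ is determined by its generic stalk, and so is unique. In characteristic zero the Grothendieck ring of varieties over a field is additively generated by smooth projective varieties. Thus Theorem \ref{thm:ochiai} applies to the fibres of $\xi$. Applying it at a lift of $x$, we see that $\Tr_\xi(x,\F_q)\in\Z$.

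\begin{lem}\label{lem:operations}
The good classes on $M_n$ form a subring. They are preserved by pullback along morphisms $M_m\to M_n$, and by pushforward along coordinate projections $M_n\to M_m$. Under these operations trace functions are respectively added or multiplied, pulled back, and summed over the $\F_q$-points of the fibres.
\end{lem}
\begin{proof}
Only the pushforward needs comment. We may forget one coordinate at a time. Now $M_n$ is the complement of disjoint sections in $\PP^1\times M_{n-1}$, so the result follows from Lemma \ref{lem:tame} and the Grothendieck--Lefschetz trace formula.
\end{proof}

\subsection{Traces and $p$-adic monodromy}

\begin{prop}\label{prop:unitroot}
Let $\xi$ be a good class on $M$. There is a continuous homomorphism $\rho$ from $\pi_1(M[1/p])$ to a finite group with the following property. Suppose that
\begin{itemize}
\item $K/\Q_p$ is finite, with residue field $\F_q$,
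\item $t\in M(\cO_K)$ has reduction $\bar t$, and
\item the image of $G_K$ under the pullback of $\rho$ by $t$ is a $p$-group.
\end{itemize}
Then for each $j\ge 1$ the limit $\lim_{s\to\infty}\Tr_\xi(\bar t,\F_{q^{jp^s}})$ exists in $\Z_p$, and it is independent of $j$.
\end{prop}
\begin{proof}
Write $V_p(\xi)=\sum n_i[V_i]$, choose a lattice in each lisse sheaf $V_i$, and let $\rho$ be the direct sum of their reductions modulo $p$. Under our hypotheses, $G_K$ acts on each stalk $V_{i,t}$ through a pro-$p$ group.

Write the stalk of $V_p(\xi)$ at $t$ as $\sum m_W[W]$, with the $W$ distinct and irreducible and $m_W\ne 0$. Let $w\in W_K$ lift Frobenius. Since $V_3(\xi)$ is lisse on $M[1/3]$, Theorem \ref{thm:ochiai} gives
\[\Tr_\xi(\bar t,\F_{q^k})=\sum_W m_W\tr\bigl(w^k\mid D_{\mathrm{pst}}(W)\bigr)\qquad(k\ge 1).\]
It suffices to show that each eigenvalue $\gamma$ of $w$ on $D=D_{\mathrm{pst}}(W)$ is congruent to $0$ or $1$ modulo the maximal ideal of $\overline{\Z}_p$. Indeed, $\gamma^{jp^s}$ then tends to $0$ or $1$ respectively, for every $j$.

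Each $W$ is a subquotient of the cohomology of a smooth projective variety. So the jumps of its Hodge filtration are non-negative, and by weak admissibility so are the slopes of $D$. The slope zero part $D_0$ is stable under $\varphi$, under the monodromy operator and under the Galois action, and $0\le t_H(D_0)\le t_N(D_0)=0$. Hence $D_0$ is weakly admissible, and as $W$ is irreducible, $D_0$ is $0$ or $D$.

In the first case all of the $\gamma$ have positive valuation. In the second case all of the Hodge--Tate weights of $W$ vanish, so $W$ is potentially unramified, and the $\gamma$ are the eigenvalues of $w$ on $W$ itself. These are congruent to $1$, because $W$ is a subquotient of some $V_{i,t}$.
\end{proof}

\section{A family of genus one curves.}\label{sec:family}

\subsection{The construction}\label{subsec:construction}
Let $N\in\{3,4\}$. Let $Y$ be the moduli scheme over $\Z[1/N]$ of elliptic curves with a basis of the $N$-torsion, let $E\to Y$ be the universal curve, and let $\cG=\GL_2(\Z/N)$. We write a point of the fibre power $E^4$ as $(P_1,P_2,P_3,L)$, and put $P_4=0$. Let $x_L$ be the quotient map from $E$ to a projective line by the involution $P\mapsto L-P$.

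The twelve homomorphisms
\[P_i-P_j,\qquad P_i+P_j-L\qquad(1\le i<j\le 4)\]
from $E^4$ to $E$, together with their negatives, form a root system of type $D_4$ which spans $\Z^4$. (They are the $e_i\pm e_j$, where formally $e_i=P_i-L/2$.) We call their kernels \emph{mirrors}. Arrangements of this kind were studied by Looijenga \cite{Loo}, and the blow-ups below are of the type introduced in \cite{DCP}.

The locus $x_L(P_i)=x_L(P_j)$ is the sum of the two mirrors with indices $i,j$. So on the complement $U$ of the mirrors we have a morphism
\[t=\crs\bigl(x_L(P_1),\dots,x_L(P_4)\bigr):U\to M.\]
The three partitions of $\{1,2,3,4\}$ into pairs divide the mirrors into three divisors $T_0,T_1,T_\infty$, each consisting of four mirrors, with
\[\operatorname{div}(t)=T_0-T_\infty,\qquad\operatorname{div}(1-t)=T_1-T_\infty.\]
Two distinct mirrors belong to the same $T_i$ if and only if their roots are orthogonal.

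Let $B$ be the blow-up of $E^4$ along the zero section. Its exceptional divisor is canonically $Y\times\PP^3$, with $\cG$ acting trivially on $\PP^3$. We use coordinates $(w_1:w_2:w_3:\mu)$ on $\PP^3$, and put $w_4=0$. We keep the same names for the strict transforms of the mirrors and of the $T_i$, and we let $X\subset B$ be the complement of the mirrors. Thus
\[X-U=Y\times S,\]
where $S\subset\PP^3$ is the complement of the planes $w_i=w_j$ and $w_i+w_j=\mu$. Each $T_i$ has multiplicity $4$ along the zero section, so $t$ extends to a morphism $\pi:X\to M$.

Locally on $Y$, choose a Weierstrass equation, with coefficients $a_1,\dots,a_6$ and standard parameter $z$ at the origin. When $L$ is near $0$, the function $z(P)z(L-P)$ is a local coordinate on the target of $x_L$. Along an arc $z(P_i)=uw_i$, $z(L)=u\mu$, its values at the $P_i$ are $-u^2(w_i^2-\mu w_i)+O(u^3)$, and their cross-ratio is $t+O(u^2)$. So the restriction of $\pi$ to $Y\times S$ is given by
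\begin{equation}\label{eq:g}
g:S\to M,\qquad g=\crs(w_1^2-\mu w_1,\dots,w_4^2-\mu w_4).
\end{equation}
In characteristic $2$ we have $z(P)z(-P)=z^2+a_1z^3+\cdots$, so along such an arc with $\mu=0$ we have more precisely
\begin{equation}\label{eq:firstorder}
t=\crs(w_1^2+ua_1w_1^3,\dots,w_4^2+ua_1w_4^3)+O(u^2).
\end{equation}

\begin{lem}\label{lem:compactify}
There is a $\cG$-equivariant open immersion of $X$ into a proper $Y\times M$-scheme $\overline X$ such that, in a neighbourhood of $\overline X-X$, the scheme $\overline X$ is smooth over $Y\times M$ and $\overline X-X$ is a relative normal crossings divisor.
\end{lem}
\begin{proof}
Let $b$ be a geometric point of $B$ lying on two of the $T_i$. It defines a non-zero homomorphism from the root lattice either to the points of an elliptic curve or, up to scalars, to its Lie algebra. The roots whose mirrors contain $b$ are those in the kernel.

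These roots include a system of type $A_2$, whose mirrors lie one in each $T_i$. No root is orthogonal to this $A_2$. Hence they form an irreducible proper subsystem, which must be of type $A_2$ or $A_3$. In either case they span a direct summand of the root lattice. Using a basis of $\Z^4$ adapted to this summand, we see the following, in every characteristic.
\begin{itemize}
\item At a point of type $A_2$, each $T_i$ has one branch, and any two of these branches are transverse relative to $Y$.
\item The points of type $A_3$ form a closed subscheme which is smooth over $Y$ and of codimension $3$. In each projectivised normal space, the six mirrors cut out the six lines joining four points in general position. The $T_i$ cut out the three singular conics through these points.
\end{itemize}

Let $B'$ be the blow-up of $B$ along the locus of type $A_3$, and take strict transforms again. Locally on $B'$ we can write $t=\theta_0/\theta_\infty$, where $\theta_i$ is an equation for $T_i$. Let $\overline X\subset B'\times M$ be defined by $\theta_0=t\theta_\infty$, where $t$ now denotes the coordinate on $M$.

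At a point where $\theta_0=\theta_\infty=0$, these two functions are part of a system of coordinates on $B'$ relative to $Y$. This remains true after adjoining an equation of the exceptional divisor of $B'\to B$, if that divisor contains the point. The remaining points of $\overline X-X$ lie on the exceptional divisor and on no $T_i$. There the restriction of $t$ to each exceptional plane is smooth, since its fibres are the smooth conics through the four points. In both cases the assertion follows.
\end{proof}

\subsection{Singularities}

\begin{lem}\label{lem:sing}
Let $x$ be a geometric point of $X$ at which $X\to Y\times M$ is not smooth. Then one of the following holds.
\begin{enumerate}
\item The characteristic is not $2$, $x$ lies in $U$, and the $P_i$ are the four ramification points of $x_L$. In this case $\pi:X\to M$ is smooth at $x$.
\item The characteristic is $2$, the elliptic curve is supersingular, and $x\in Y\times S$ satisfies $\mu=\sum w_i=0$. In this case there is an \'etale morphism $(u,v,y)$ from a neighbourhood of $x$ to $\A^2\times S$ such that $u(x)=v(x)=0$, the divisor $Y\times S$ is defined by $u=0$, and $t=g(y)+uv$.
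\end{enumerate}
In both cases the $j$-invariant of the elliptic curve is $2^8(t^2-t+1)^3/t^2(1-t)^2$.
\end{lem}
\begin{proof}
Up to a translation we may move any one of the four points while fixing the others, and each partial derivative of the cross-ratio is non-zero. So if $x\in U$, then $x_L$ is ramified at every $P_i$. This is impossible in characteristic $2$, where $x_L$ has at most two ramification points. In other characteristics, $t$ restricts on this locus to the Legendre parameter, which is \'etale. This gives (1).

Suppose that $x\in Y\times S$, and let $y_0$ be its image in $S$. Then $y_0$ is a critical point of $g$, so $2w_i=\mu$ for all $i$ by \eqref{eq:g}. As the $w_i$ are distinct, the characteristic is $2$ and $\mu=0$.

A tangent vector $(c_i)$ at $(w_1^2,\dots,w_4^2)$ is killed by $d\crs$ if and only if $c_i=Q(w_i^2)$ for some polynomial $Q$ of degree at most $2$. Varying $\mu$ gives the vector $(w_i)$. Therefore $\prod(w-w_i)$ is proportional to a polynomial of the form $Q(w^2)-w$. In particular $\sum w_i=0$. Moreover $\prod(w-w_i)$ cannot also be proportional to a polynomial of the form $Q(w^2)-w^3$, so $d\crs$ does not kill the vector $(w_i^3)$.

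Now let $u$ be a local equation for $Y\times S$, let $y=(z(P_1):z(P_2):z(P_3):z(L))$, and define $v$ by $t=g(y)+uv$. By \eqref{eq:firstorder} and the previous paragraph, the restriction of $v$ to the curve $Y\times\{y_0\}$ is a unit times $a_1$. The failure of smoothness at $x$ forces $v(x)=0$. But $a_1$ is the Hasse invariant, which has simple zeros. So the curve is supersingular, and $(u,v,y)$ is \'etale at $x$. This gives (2).

The last assertion is the usual formula in case (1), and reads $0=0$ in case (2).
\end{proof}

Take $N=3$, and let $\cO$ be the strict henselisation of $M$ at the generic point of $M_{\F_2}$. Put $X_\cO=X\times_M\Spec\cO$ and $S_\cO=S\times_M\Spec\cO$. In characteristic $2$, the function $g$ is not constant on the line $\mu=\sum w_i=0$. So $X_\cO$ is smooth over $\cO$ away from finitely many closed points, all as in case (2) above.

\begin{lem}\label{lem:vanishing}
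Let $x$ be one of these points, and let $\lambda$ be an odd prime. Then the stabiliser of $x$ in $\cG$ acts trivially on the vanishing cycles $R^i\Phi(\Q_\lambda)_x$ of $X_\cO$, for all $i$.
\end{lem}
\begin{proof}
The singularity is an isolated hypersurface singularity in relative dimension $4$. So the vanishing cycles are concentrated in degree $4$ (Expos\'e I, \S4 of \cite{SGA7}), where they agree with the nearby cycles $R^4\Psi$. The divisor $D=Y\times S_\cO$ has smooth generic fibre, and the Gysin morphism on generic fibres gives an equivariant map
\begin{equation}\label{eq:gysin}
R^2\Psi_D(\Q_\lambda)_x(-1)\longrightarrow R^4\Psi_{X_\cO}(\Q_\lambda)_x.
\end{equation}
The projection $D\to S_\cO$ is smooth and $\cG$-invariant. Writing $y_0$ for the image of $x$, it identifies the source of \eqref{eq:gysin} with $R^2\Psi_{S_\cO}(\Q_\lambda)_{y_0}(-1)$, on which the stabiliser acts trivially. So it is enough to show that \eqref{eq:gysin} is surjective.

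This is an \'etale local question, which no longer involves $\cG$. By Lemma \ref{lem:sing}, we may replace $X_\cO$ by the hypersurface $uv+g(y)=t$. This is the chart $v_0=1$ of
\[\widehat X=\{uv_1+(g(y)-t)v_0=0\}\subset(\A^1\times S\times\PP^1)\otimes_\Z\cO.\]
The generic fibre of $\widehat X$ is the blow-up of that of $\A^1\times S$ along $\{u=0,\ g=t\}$, which is smooth of codimension $2$. Now $\A^1\times S$ is smooth, and nearby cycles commute with proper direct images. So the formula for the cohomology of a blow-up shows that the Gysin map of the exceptional divisor is an isomorphism
\[R^2\Psi_{S_\cO}(\Q_\lambda)_{y_0}(-1)\xrightarrow{\ \sim\ }H^4\bigl(\PP^1,R\Psi_{\widehat X}(\Q_\lambda)\bigr),\]
where $\PP^1$ is the fibre over $(0,y_0)$. Along this fibre $\widehat X$ is smooth over $\cO$ wherever $v_1\ne 0$, that is, away from $x$. Hence restriction to $x$ identifies the right hand side with $R^4\Psi(\Q_\lambda)_x$. The composite of these two isomorphisms is \eqref{eq:gysin}.
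\end{proof}

\subsection{Good reduction}
Let $W_\lambda$ be the lisse sheaf on $Y[1/\lambda]$ with stalks $\Sym^{10}H^1(E,\Q_\lambda)$. We have $[H^1]=1+[\Q_\lambda(-1)]-[H^*(E)]$ and
\[[\Sym^{k+1}H^1]=[H^1][\Sym^kH^1]-[\Sym^{k-1}H^1(-1)].\]
So there is an integer combination $\xi$ of the varieties $((X\times_YE^a)/\cG)\times\A^b$ over $M_\Q$ such that, for every $\lambda$,
\[e_\lambda(\xi)=\sum_i(-1)^i\bigl[(R^i\pi_!W_\lambda)^\cG\bigr].\]
These sheaves on $M_\Q$ do not depend on $N$, as one sees by passing to level $12$. Replacing $X\to M$ by $Y\to M_0$, we obtain in the same way a class $\delta$ on $M_0$.

\begin{prop}\label{prop:good}
The classes $\xi$ and $\delta$ are good.
\end{prop}
\begin{proof}
Let $\overline Y$ be the compactified modular curve. For $\delta$, apply Lemma \ref{lem:tame} to $\overline Y$ for both values of $N$.

For $\xi$, fix an odd prime $\lambda$ and work over $\Z[1/N\lambda]$. Let $\cK$ be the direct image with compact supports of $W_\lambda$ under $X\to\overline Y\times M$. By Lemmas \ref{lem:compactify} and \ref{lem:sing}, its cohomology sheaves are lisse on $Y\times M$ away from the locus where $j$ is the given function of $t$. That locus is finite over $M$, so it is closed in $\overline Y\times M$ and misses the cusps. By Lemma \ref{lem:tame}, $\cK$ is locally acyclic over $M$ near the cusps.

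Over $Y\times M$, the complex $\cK$ is the proper direct image of the extension by zero of $W_\lambda$ to $\overline X$. This extension is locally acyclic over $M$ along $\overline X-X$, and wherever $\pi$ is smooth. By Lemma \ref{lem:sing}, this covers every point of residue characteristic other than $2$. Taking $N=4$, we conclude that the $(R^i\pi_!W_\lambda)^\cG$ are lisse on $M[1/2\lambda]$.

By Zariski--Nagata purity, it remains to show that they are unramified at the generic point of $M_{\F_2}$. Take $N=3$. By what we have just seen, the cone of the specialisation map from the special to the geometric generic stalk of $R\pi_!W_\lambda$ over $\cO$ is
\[\bigoplus_xR\Phi(\Q_\lambda)_x\otimes W_{\lambda,x},\]
where $x$ runs over the points of Lemma \ref{lem:vanishing}. It is enough to show that this has no $\cG$-invariants.

The stabiliser of $x$ is the automorphism group $\SL_2(\F_3)$ of the supersingular curve, which acts faithfully and with trivial determinant on $H^1$. It has $2$ central elements, $6$ elements of order $4$, and $16$ of order $3$ or $6$. Their traces on $\Sym^{10}H^1$ are $11$, $-1$ and $-1$ respectively. Since $22-6-16=0$, there are no invariants in $W_{\lambda,x}$, and we are done by Lemma \ref{lem:vanishing}.
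\end{proof}

For an elliptic curve $E/\F_q$, let $a_{10}(E)$ be the trace of Frobenius on $\Sym^{10}H^1(E)$, and let $X_{E,t}$ be the fibre of the above construction at $(E,t)$. The trace formula gives
\begin{equation}\label{eq:traces}
\Tr_\delta(\F_q)=\sum_E\frac{a_{10}(E)}{\#\Aut E},\qquad
\Tr_\xi(t,\F_q)=\sum_E\frac{a_{10}(E)}{\#\Aut E}\,\#X_{E,t}(\F_q),
\end{equation}
where the sums are over isomorphism classes over $\F_q$.

\section{Counting points modulo $p$.}\label{sec:count}

\subsection{The Cartier operator}
For polynomials or Laurent polynomials in $f_0,\dots,f_m$ over an $\F_p$-algebra, let $\Car$ be the linear operator which sends $\prod f_i^{pk_i+p-1}$ to $\prod f_i^{k_i}$ and kills all other monomials. It kills partial derivatives, and $\Car(Q^pP)=Q\,\Car(P)$ if $Q$ has coefficients in $\F_p$. Over $\F_p$ it is the Cartier operator on the forms $P\,df_0\wedge\dots\wedge df_m$. In particular it commutes with substitutions in $\GL_{m+1}(\F_p)$.

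We need a simple case of the congruence formula of Katz and Fulton (Expos\'e XXII of \cite{SGA7}, and \cite{Ful}).

\begin{lem}\label{lem:fulton}
Let $P\in\F_q[f_0,\dots,f_m]$ be homogeneous of degree $d(p-1)$ with $d\ge 1$, and let $P^{(i)}$ be obtained by raising its coefficients to the power $p^i$. Let $\Car_P$ be the composite of the operators $Q\mapsto\Car(P^{(i)}Q)$ for $i=0,\dots,r-1$, applied in that order to forms of degree $d-m-1$. Then
\[\sum_{f\in\PP^m(\F_q)}\Nm(P(f))=(-1)^m\tr\Car_P.\]
In particular, the sum is zero if $d\le m$.
\end{lem}
\begin{proof}
Put $\widetilde P=P^{(q-1)/(p-1)}$, so that $\Car_P(Q)=\Car^r(\widetilde PQ)$. Then $\tr\Car_P$ is the sum of the coefficients in $\widetilde P$ of the monomials whose exponents are all positive multiples of $q-1$. These monomials sum to $(-1)^{m+1}$ over $\F_q^{m+1}$, and all others sum to $0$. Now divide by $q-1$.
\end{proof}

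\subsection{The trace of $\xi$}
Let $f=f_0+f_1x+\dots+f_4x^4$ be a binary quartic, with invariants
\begin{align*}
I&=12f_0f_4-3f_1f_3+f_2^2,\\
J&=72f_0f_2f_4+9f_1f_2f_3-27f_0f_3^2-27f_1^2f_4-2f_2^3.
\end{align*}
For a binary form of any degree, we write $f(\infty)$ for the top coefficient. Let $A$ be the coefficient of $x^{p-1}$ in $f^{(p-1)/2}$. This is the Hasse invariant of $y^2=f(x)$ and of its Jacobian $y^2=x^3-\frac I3x-\frac J{27}$, so it lies in $\F_p[I,J]$. The monomials $I^aJ^b$ in $A^{10}$ satisfy $2a+3b=5(p-1)$. Therefore
\begin{equation}\label{eq:A10}
A^{10}\equiv c\,(IJ)^{p-1}\pmod{(I^p,J^p)}
\end{equation}
for some $c\in\F_p$.

Put $R=\bigl(f(0)f(1)f(\infty)f(t)\bigr)^{(p-1)/2}$. By \eqref{eq:A10}, $\Car(IA^{10}R)$ is a quadratic form lying in the ideal $(I,J)$. So we may define $H\in\F_p[t]$ by
\begin{equation}\label{eq:H}
\Car(IA^{10}R)=H(t)\,I.
\end{equation}

\begin{prop}\label{prop:trace}
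For every $q$ and every $t\in M(\F_q)$, we have
\[\Tr_\xi(t,\F_q)\equiv\Nm(H(t))+12+21\Tr_\delta(\F_q)\pmod p.\]
\end{prop}
\begin{proof}
All congruences are modulo $p$. Let $\Sigma$ run over the subsets of $\{0,1,\infty,t\}$ of even size, and put $\chi_\Sigma(f)=\chi(\prod_{x\in\Sigma}f(x))$. This is a function on the projective space of binary forms of any given degree. Let $b_\Sigma$ be its sum over the projective line of linear forms. Then $b_\emptyset=q+1$, and $b_\Sigma=0$ if $\#\Sigma=2$. When $\#\Sigma=4$ we write $b$ for $b_\Sigma$.

\medskip{\sl Step 1: Reduction to sums over quartics.}
The part of \eqref{eq:traces} coming from $U$ counts genus one double covers of $\PP^1$ with rational points above $0,1,\infty,t$. Such a cover is given by $y^2=f(x)$ with $f$ squarefree, together with square roots of the four values of $f$, up to rescaling $y$. Quadratic twisting does not change $a_{10}$, so the terms of odd degree in $\prod(1+\chi(f(x)))$ cancel. We obtain
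\begin{equation}\label{eq:split}
\Tr_\xi(t,\F_q)=\sum_\Sigma s_\Sigma+\Tr_\delta(\F_q)\,\#S_t(\F_q),\qquad
s_\Sigma=\sum_{\substack{f\in\PP^4(\F_q)\\ \text{squarefree}}}\chi_\Sigma(f)a_{10}(f),
\end{equation}
where $S_t=g^{-1}(t)$.

The stabiliser in $\PGL_2(\F_q)$ of a squarefree quartic has order dividing $24$, so $s_\emptyset\equiv 0$. By Lemma \ref{lem:fulton} we have $\Nm(A(f))\equiv-\sum_{x\in\PP^1(\F_q)}\chi(f(x))$ for every $f$. Hence $a_{10}(f)\equiv\Nm(A(f))^{10}$ when $f$ is squarefree.

\medskip{\sl Step 2: The sum over all quartics.}
Suppose that $\#\Sigma=2k$ with $k\in\{1,2\}$. Put $R_\Sigma=\prod_{x\in\Sigma}f(x)^{(p-1)/2}$, and
\[P=A^{10}R_\Sigma,\qquad P'=c(IJ)^{p-1}R_\Sigma.\]
The operators $\Car_P$ and $\Car_{P'}$ act on forms of degree $k$. By \eqref{eq:A10}, they preserve the ideal $(I,J)$ and agree modulo it. If $k=1$, they are therefore equal. If $k=2$, their traces differ by the difference of their eigenvalues on $I$. These eigenvalues are $\Nm(H(t))$ and $c^r\Nm(H')$, where $H'$ is the scalar $\Car(J^{p-1}R)$.

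On the other hand, $\sum\Nm(P')$ is $c^r$ times the sum of $\chi_\Sigma$ over the locus $IJ\ne 0$. The indicator function of this locus is
\[\mathbf 1_{I=J=0}+\mathbf 1_{I\ne 0}+\mathbf 1_{J\ne 0}-1.\]
The quartics with $I=J=0$ are uniquely of the form $\ell^3\ell'$, with $\ell$ and $\ell'$ linear forms up to scalars. So the first term contributes $b_\Sigma^2$. By Lemma \ref{lem:fulton}, the second and fourth terms contribute $0$, and the third contributes $0$ if $k=1$ and $\Nm(H')$ if $k=2$. Thus
\[\sum_{f\in\PP^4(\F_q)}\chi_\Sigma(f)\Nm(A(f))^{10}\equiv
\begin{cases}0&\text{if }k=1,\\ \Nm(H(t))+c^rb^2&\text{if }k=2.\end{cases}\]

\medskip{\sl Step 3: The singular quartics.}
If $f$ has a root of multiplicity at least $3$, then $A(f)=0$. Call the other non-squarefree quartics \emph{nodal}. For these, $\Nm(A(f))=\pm1$ by the formula in Step 1.

Consider the map $\PP^1(\F_q)\times\PP^2(\F_q)\to\PP^4(\F_q)$ given by $(\ell,Q)\mapsto\ell^2Q$. The sum of $\chi_\Sigma(\ell^2Q)$ over the source is $0$, by Lemma \ref{lem:fulton} applied to $\PP^2$. Each non-squarefree quartic has exactly one preimage, with two exceptions: the square of a split squarefree quadratic has two, and the square of an irreducible quadratic has none. So the sum of $\chi_\Sigma$ over the nodal quartics is congruent to
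\[-b_\Sigma^2-\binom{q+1-2k}{2}+\frac{q^2-q}2.\]
Subtracting this from the result of Step 2, we find that $s_\Sigma\equiv 1$ if $k=1$, and that $s_\Sigma\equiv\Nm(H(t))+(c^r+1)b^2+6$ if $k=2$. Hence
\begin{equation}\label{eq:open}
\sum_\Sigma s_\Sigma\equiv\Nm(H(t))+(c^r+1)b^2+12.
\end{equation}

\medskip{\sl Step 4: The exceptional divisor.}
We first compute $\Tr_\delta(\F_q)$. It is $(q-1)^{-1}$ times the sum of $a_{10}$ over the pairs $(I,J)\in\F_q^2$ with $4I^3\ne J^2$. As in the proof of Lemma \ref{lem:fulton}, the sum of $\Nm(A)^{10}$ over all pairs is $c^r$. The $q-1$ non-zero singular pairs contribute $1$ each. So $\Tr_\delta(\F_q)\equiv-(c^r+1)$.

By \eqref{eq:g}, the points of $S_t$ correspond to genus zero double covers of $\PP^1$, with points above $0,1,\infty,t$ and with a marked branch point distinct from these four. Write the cover as $y^2=\ell\ell'$, where $\ell$ vanishes at the marked branch point and $\ell'$ is not proportional to $\ell$. There are $q-3$ choices for $\ell$ up to scalars. Counting as in Step 1, we get
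\[\#S_t(\F_q)=\sum_\Sigma\sum_\ell\bigl(\chi_\Sigma(\ell)b_\Sigma-1\bigr)
=q(q-3)-6(q-3)+b^2-(q-3)\equiv b^2+21.\]
On substituting these values and \eqref{eq:open} into \eqref{eq:split}, the terms in $b^2$ cancel, and the proposition follows.
\end{proof}

\subsection{The polynomial $H$ has a root}
We first prove a lemma on modular forms of level one. We write $\tq$ for the parameter at the cusp, $\theta=\tq\,d/d\tq$, and $U_p(\sum a_n\tq^n)=\sum a_{pn}\tq^n$. We use the following theorem of Katz \cite{Katz}: a modular form of weight $k$ in characteristic $p$ which is killed by $\theta$ is uniquely of the form $A^eh^p$, where $h$ is a modular form, $0\le e\le p-1$ and $p\mid k+e$. The pairing between weights $12$ and $-10$ in the proof is a standard device; compare \cite{DJ}.

\begin{lem}\label{lem:Up}
Let $Q\in\F_p[j]$ have degree exactly $2$. Then $U_p$ does not kill both $\Delta$ and $\Delta Q(j)$ in $\F_p((\tq))$.
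\end{lem}
\begin{proof}
Suppose that it does. For $m\ge 2$, let $F_m=\tq^{-m}+O(\tq^{-1})$ be the weakly holomorphic form of weight $-10$ with integer coefficients obtained by multiplying $E_{14}/\Delta^2$ by a polynomial in $j$. By Bol's identity $\theta^{11}F_m$ has weight $12$, and it is killed by $U_p$ modulo $p$. So for each $m\in\{-1,1,2,\dots,p-1\}$ there is a form $g_m=\tq^{-m}+\cdots$ in $\Delta\,\F_p[j]$ which is killed by $U_p$.

Write $F_p=\tq^{-p}+\sum_{n\ge-1}c_n\tq^n$ modulo $p$. The product $g_mF_p$ is the reduction of a weakly holomorphic form of weight $2$, so its constant term vanishes. The terms $\tq^{-p}$ and $c_0$ do not contribute to this constant term, since $U_pg_m=0$. Taking $m=-1,1,\dots,p-1$ in turn, we find that $c_m=0$ for each of these $m$.

Thus $\theta F_p$ is a holomorphic form modulo $p$ of weight $p-9$ which vanishes to order greater than $p$ at the cusp. It is therefore zero. Now $F_p\Delta^p$ is a non-zero holomorphic form of weight $12p-10$ killed by $\theta$. As $p\ge 11$, Katz's theorem gives $F_p\Delta^p=A^{10}h^p$ with $h$ of weight $2$ and level one. There is no such non-zero $h$.
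\end{proof}

\begin{prop}\label{prop:root}
The polynomial $H$ is non-zero, and has a root in $\Fpbar-\{0,1\}$.
\end{prop}
\begin{proof}
The substitutions $x\mapsto 1-x$ and $x\mapsto 1/x$ preserve $I$ and $A$. So \eqref{eq:H} gives
\[H(1-t)=H(t)=t^{2(p-1)}H(1/t).\]
Write $H=\sum h_nt^n$. We claim that $h_0$ and $h_2$ are not both zero. Granting this, $H$ vanishes to the same order $a\le 2$ at $0$ and $1$, and has degree $2(p-1)-a>2a$, which proves the proposition. Suppose then that $h_0=h_2=0$.

\medskip{\sl Step 1: Formulae for $h_0$ and $h_2$.}
Put $\Theta=IA^{10}$ and $\partial_i=\partial/\partial f_i$, and let $*$ denote the involution $f_i\mapsto f_{4-i}$. Let $R_n$ be the coefficient of $t^n$ in $(f(0)f(t))^{(p-1)/2}$, so that $R=\sum_{n,n'}t^nR_nR_{n'}^*$. Give $f_i$ the weight $i-2$. Then $I$ and $\Theta$ have weight $0$, the product $R_nR_{n'}^*$ has weight $n-n'$, and $\Car$ divides weights by $p$. Hence $h_nI=\Car(\Theta R_nR_n^*)$. We have
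\[R_0=f_0^{p-1},\qquad R_2=-\tfrac12f_0^{p-2}f_2+\tfrac38f_0^{p-3}f_1^2.\]
Let a subscript $\circ$ denote restriction to $f_0=f_4=0$. Extracting the coefficient of $(f_0f_4)^{p-1}$, we find
\[h_0I_\circ=\Car(\Theta_\circ),\qquad h_2I_\circ=\Car\bigl((DD^*\Theta)_\circ\bigr),\qquad
D=-\tfrac12f_2\partial_0+\tfrac3{16}f_1^2\partial_0^2,\]
where $\Car$ is now the operator in the variables $f_1,f_2,f_3$.

\medskip{\sl Step 2: Integration by parts.}
Since $\Theta$ is invariant under $\SL_2$, we have
\[\partial_0\Theta=-f_1^{-1}(2f_2\partial_1+3f_3\partial_2+4f_4\partial_3)\Theta,\]
together with the image of this relation under $*$. Using these repeatedly, we can write $(DD^*\Theta)_\circ=\mathcal D\Theta_\circ$, where $\mathcal D$ is a differential operator on $\F_p[f_1^{\pm1},f_2,f_3^{\pm1}]$ of degree and weight zero.

Each use of the relations raises the degree in $f_2$ by at most one, and only the term $\nabla=-2f_2f_1^{-1}\partial_1$, or $\nabla^*$, does raise it. So the part of $\mathcal D$ of highest degree in $f_2$ is $\mathcal D_1\mathcal D_1^*$, where $\mathcal D_1=-\frac12f_2\nabla+\frac3{16}f_1^2\nabla^2$. The formal adjoint of $\mathcal D_1$ sends $1$ to $(1-\frac34)f_2^2/f_1^2$.

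Put $b=f_2$ and $e=f_1f_3$. Since $\Car$ kills derivatives, $\Car(\mathcal D\Theta_\circ)=\Car(\kappa\Theta_\circ)$, where $\kappa$ is the image of $1$ under the adjoint of $\mathcal D$. By the above, $\kappa$ is a polynomial in $b^2/e$ with leading term $\frac1{16}(b^2/e)^2$. On Laurent polynomials in $b$ and $e$, the operator $\Car$ agrees with the one for the two variables $b,e$. So our assumption says that the Cartier operator kills $A^{10}\eta_0$ and $A^{10}\eta_2$, where
\[\eta_0=(b^2-3e)\,db\wedge de,\qquad\eta_2=\kappa\,\eta_0,\]
and $A$ is the Hasse invariant of $y^2=x^3+bx^2+ex$.

\medskip{\sl Step 3: Passing to level one.}
This curve admits a $2$-isogeny, preserving $dx/y$ up to sign, to the curve with parameters $(-2b,b^2-4e)$. The invariants of the latter define a map to the $(I,J)$-plane,
\[\beta(b,e)=(b^2+12e,\ 72be-2b^3),\]
and $\beta^*A=A$. The map $\beta$ is finite of degree $3$, and
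\[\beta^*(dI\wedge dJ)=216(b^2-4e)\,db\wedge de,\qquad\beta^*(4I^3-J^2)=432\,e\,(b^2-4e)^2.\]
The trace $\beta_*$ on $2$-forms preserves regularity and commutes with the Cartier operator. So the Cartier operator kills $A^{10}\beta_*\eta_0$ and $A^{10}\beta_*\eta_2$.

Give $b,e,I,J$ the degrees $1,2,2,3$. The regular form $\beta_*(db\wedge de)$ has degree $3$, while $dI\wedge dJ$ has degree $5$, so it is zero. Since $b^2-3e=\frac1{16}\beta^*I+\frac{15}{16}(b^2-4e)$, we get
\[\beta_*\eta_0=\tfrac5{384}\,dI\wedge dJ\ne 0.\]
The form $\eta_2$ has a pole of order exactly $2$ along $e=0$, and is regular elsewhere. The map $\beta$ is generically \'etale along this line, and maps it birationally onto the curve $4I^3=J^2$. Hence $\beta_*\eta_2=Q(j)\,dI\wedge dJ$ for a polynomial $Q$ of degree exactly $2$.

Finally, substitute the Tate curve: $I=u^4E_4/16$ and $J=-u^6E_6/32$ in $\F_p((\tq))[u^{\pm1}]$. Then $A=u^{p-1}$, and $dI\wedge dJ$ is a non-zero constant times $u^{10}\Delta\,\omega$, where $\omega=\frac{du}u\wedge\frac{d\tq}{\tq}$. For $\phi\in\F_p((\tq))$, the Cartier operator sends $u^{10p}\phi\,\omega$ to $u^{10}(U_p\phi)\,\omega$. So $U_p$ kills both $\Delta$ and $\Delta Q(j)$, contradicting Lemma \ref{lem:Up}.
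\end{proof}

The next statement is all that we will use from sections \ref{sec:family} and \ref{sec:count}, apart from Proposition \ref{prop:root}.

\begin{cor}\label{cor:indicator}
For each $k\ge 1$ there is a good class $\psi_k$ on $M$ such that, for all $q$ and all $t\in M(\F_q)$,
\[\Tr_{\psi_k}(t,\F_q)\equiv\begin{cases}1&\text{if }H(t)=0,\\0&\text{otherwise}\end{cases}\pmod{p^k}.\]
\end{cor}
\begin{proof}
Take $\psi_k=1-(\xi-12-21\delta)^{(p-1)p^k}$, and apply Propositions \ref{prop:good} and \ref{prop:trace}.
\end{proof}

\section{Solving equations with cross-ratios.}\label{sec:cross}

\subsection{}
By Proposition \ref{prop:root}, we can fix a root $\alpha\in\Fpbar-\{0,1\}$ of $H$. Say that a subset of $\PP^1(\Fpbar(z))$ is \emph{$\alpha$-closed} if, whenever it contains three distinct points $a,b,c$, it contains the point $d$ with $\crs(a,b,c,d)=\alpha$. The proof of the following lemma uses a form of Hua's identity.

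\begin{lem}\label{lem:staudt}
An $\alpha$-closed set containing $0,1,\infty$ and $z$ contains $\F_p[z]$.
\end{lem}
\begin{proof}
Let $\mathcal A$ be the set of finite points of an $\alpha$-closed set containing $0$ and $\infty$. Taking $c=\infty$, we see that $(1-\alpha)a+\alpha b\in\mathcal A$ for all $a,b\in\mathcal A$. In particular, multiplication by $\alpha$ and by $1-\alpha$ preserve $\mathcal A$. Both are roots of unity, so they act bijectively on $\mathcal A$. Hence $\mathcal A$ is closed under addition, and is an $\F_p$-vector space.

The image of an $\alpha$-closed set under $x\mapsto 1/x$ is $\alpha$-closed. So the inverses of the non-zero elements of $\mathcal A$, together with $0$, also form an $\F_p$-vector space. Suppose now that $1\in\mathcal A$. If $a\in\mathcal A-\{0,-1\}$, the identity
\[\frac1a-\frac1{a+1}=\frac1{a^2+a}\]
shows that $a^2\in\mathcal A$. Thus $\mathcal A$ is closed under squaring, and as $p$ is odd it is a ring.
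\end{proof}

\begin{prop}\label{prop:solve}
Let $F\in\F_p[z]$ have degree at least $2$. There is a continuous homomorphism $\rho$ from $\pi_1(M[1/p])$ to a finite group, and a finite set $\mathcal E\subset\Fpbar$, with the following property. Suppose that
\begin{itemize}
\item $K/\Q_p$ is finite, with residue field $\F_q$,
\item $t\in M(\cO_K)$ has reduction $\bar t\notin\mathcal E$, and
\item the image of $G_K$ under the pullback of $\rho$ by $t$ is a $p$-group.
\end{itemize}
Then the roots of $F(z)=\bar t$ generate an extension of $\F_q$ of $p$-power degree.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:staudt} to the smallest $\alpha$-closed set containing $0,1,\infty,z$. We obtain distinct elements
\[\phi_1=z,\ \phi_2,\ \dots,\ \phi_n=F(z)\]
of $\Fpbar(z)-\{0,1\}$, such that for each $i\ge 2$ we have $\crs(a,b,c,\phi_i)=\alpha$ for some distinct $a,b,c\in\{0,1,\infty,\phi_1,\dots,\phi_{i-1}\}$. Let $\crs_i:M_n\to M$ be the corresponding cross-ratio of $0,1,\infty,z_1,\dots,z_i$.

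Let $Z\subset M_{n,\F_p}$ be defined by $H(\crs_i)=0$ for $2\le i\le n$. As $H\ne 0$, the projection $z_1:Z\to\A^1$ has finite fibres, so $\dim Z\le 1$. Let $Z_{\bar t}$ denote the fibre of the last coordinate $z_n$ over $\bar t$. We can choose $\mathcal E$ and $k$ so that the following hold for all $\bar t\notin\mathcal E$.
\begin{enumerate}
\item The set $Z_{\bar t}(\Fpbar)$ has fewer than $p^k$ elements.
\item For each root $\gamma$ of $F(z)=\bar t$, the point $(\phi_1(\gamma),\dots,\phi_n(\gamma))$ lies in $M_n(\Fpbar)$, and hence in $Z_{\bar t}(\Fpbar)$.
\end{enumerate}

Let $\xi_F$ be the pushforward of $\prod_{i=2}^n\crs_i^*\psi_k$ along $z_n:M_n\to M$. By Lemma \ref{lem:operations} and Corollary \ref{cor:indicator}, it is good, and for all $m\ge 1$
\[\Tr_{\xi_F}(\bar t,\F_{q^m})\equiv\#Z_{\bar t}(\F_{q^m})\pmod{p^k}.\]
Let $\rho$ be given by Proposition \ref{prop:unitroot} for $\xi_F$, and let $K$ and $t$ be as in the statement. Choose $j$ so that every point of $Z_{\bar t}$ is defined over $\F_{q^j}$. Comparing the limits for $1$ and for $j$, we find that for large $s$
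\[\#Z_{\bar t}(\F_{q^{p^s}})\equiv\#Z_{\bar t}(\Fpbar)\pmod{p^k}.\]
By (1), this is an equality. By (2), every root of $F(z)=\bar t$ is the first coordinate of a point of $Z_{\bar t}$, and so lies in $\F_{q^{p^s}}$.
\end{proof}

\section{Main Results.}\label{sec:main}

\subsection{}
Let $T$ be the maximal tamely ramified extension of $\Q_p$. Let $\cF=\Q_p(t)$, and fix an extension of the Gauss valuation to an algebraic closure of $\cF$. The residue field of $\cF$ is $\F_p(t)$. Let $\cF_\infty$ be the compositum of $T(t)$ with the fixed field of the kernel of $G_\cF\to\pi_1(M[1/p])$. It is Galois over $\cF$, so its residue field $k_\infty$ is normal over $\F_p(t)$. Note that $k_\infty$ contains $\Fpbar$.

\begin{prop}\label{prop:gauss}
If $F\in\F_p[z]$ has non-zero derivative, then $F(z)-t$ splits into linear factors over $k_\infty$.
\end{prop}
\begin{proof}
We may assume that $\deg F\ge 2$.

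\medskip{\sl Step 1: The Galois group of $F(z)-t$ over $k_\infty$ is a $p$-group.}
Let $\rho$ be as in Proposition \ref{prop:solve}. By Abhyankar's lemma, we can choose $K_0=\Q_p(p^{1/e})$ with $p\nmid e$ such that, in the extension $\cF'/K_0(t)$ cut out by $\rho$, the inertia group of our valuation is a $p$-group. Let $\cF^0\subset\cF'\subset\cF_\infty$ be the inertia field, and let $k^0\subset k_\infty$ be its residue field.

The normalisation of $M_{\cO_{K_0}}$ in $\cF^0$ is \'etale at the centre of the valuation. So this point has an open neighbourhood $M'$ which is \'etale over $M_{\cO_{K_0}}$, and whose special fibre is an integral curve with function field $k^0$. The restriction of $\rho$ to $\pi_1(M'[1/p])$ has image a $p$-group.

By Hensel's lemma, a closed point of the special fibre with residue field $\F_q$ lifts to $M'(\cO_K)$, where $K/K_0$ is unramified with residue field $\F_q$. So Proposition \ref{prop:solve} shows that, at all but finitely many closed points, Frobenius has $p$-power order in the Galois group of $F(z)-t$ over $k^0$. By the Chebotarev density theorem this group is a $p$-group, and hence so is the Galois group over $k_\infty$.

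\medskip{\sl Step 2: This $p$-group is trivial.}
Let $k_1$ be the splitting field of $F(z)-t$ over $\Fpbar(t)$. Let $\gamma\in k_1$ be a root, and let $\sigma\in G_{k_\infty}$. For a prime $l\ne p$, the splitting field $k_l$ of $F(z^l)-t$ over $\Fpbar(t)$ is obtained from $k_1$ by adjoining $l$-th roots of all of the roots of $F(z)-t$.

By Step 1 for $F(z^l)$, the image of $G_{k_\infty}$ in $\Gal(k_l/\Fpbar(t))$ is a normal $p$-subgroup. It therefore commutes with the normal $l$-subgroup $\Gal(k_l/k_1)$. By Kummer theory, $\sigma(\gamma)/\gamma$ is an $l$-th power in $k_1$. As this holds for infinitely many $l$, the function $\sigma(\gamma)/\gamma$ has trivial divisor, and is a constant $\zeta\in\Fpbar^\times$. For some $s$ we have $\gamma=\sigma^{p^s}(\gamma)=\zeta^{p^s}\gamma$, so $\zeta=1$.
\end{proof}

We now specialise. Put $t_n=1-\zeta_{p^n}$ for $n\ge 1$, and let $L\subset\Qpbar$ be the compositum of $T$ and $\Q_{\{p\}}$. It is Galois over $\Q_p$.

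\begin{lem}\label{lem:specialise}
Let $\widetilde F\in\Z[z]$ be monic, and suppose that its reduction $F$ modulo $p$ has non-zero derivative. Then $\widetilde F(z)-t_n$ splits into linear factors over $L$ for all sufficiently large $n$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:gauss}, there is a finite Galois extension $\cF'/\cF$ inside $\cF_\infty$ over whose residue field $F(z)-t$ splits. The roots are distinct, so by Hensel's lemma $\widetilde F(z)-t$ splits over the completion of $\cF'$.

Let $C$ be the normalisation of $M_{\Q_p}$ in $\cF'$. It is dominated by the base change, to a finite extension of $\Q_p$ inside $T$, of a finite \'etale cover of $M[1/p]$. Both $t_n$ and $1-t_n$ are units in $\Z[\zeta_{p^n},1/p]$, so the fibre of that cover at $t_n$ is finite \'etale over $\Z[1/p]$. Hence every point of $C$ above $t_n$ is defined over $L$.

The valuation on $\cF'$ is a point $\eta$ of the Berkovich space $C^{\mathrm{an}}$ lying over the Gauss point. Finite \'etale covers of the germ of $C^{\mathrm{an}}$ at $\eta$ are equivalent to finite \'etale algebras over the completed residue field at $\eta$ (Theorem 3.4.1 of \cite{Ber}). So $\widetilde F(z)-t$ splits on an open neighbourhood of $\eta$. The image of this neighbourhood in $M_{\Q_p}^{\mathrm{an}}$ is open, because $C\to M_{\Q_p}$ is finite \'etale.

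Finally, $|t_n|$ tends to $1$ from below. Thus $|P(t_n)|$ tends to the Gauss norm of $P$ for every $P\in\Q_p[t]$; that is, $t_n$ tends to the Gauss point. So for large $n$ the neighbourhood contains a point above $t_n$, and $\widetilde F(z)-t_n$ splits over its residue field.
\end{proof}

We can now prove the main theorem. We use the following standard facts from the theory of the field of norms \cite{Win}, in the language of tilting \cite{Sch}. Let $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in\C_p^\flat$, and identify $t$ with $1-\varepsilon$. Then the separable closure of $\F_p((t))$ is dense in $\C_p^\flat$, and $G_{\Q_p}$ acts faithfully and isometrically on $\C_p^\flat$. Moreover, if $\varpi=t^{(p-1)/p}$, there is an equivariant isomorphism $\cO_{\C_p^\flat}/\varpi\cong\cO_{\C_p}/p$ which takes $t^{1/p^n}$ to $t_n$.

\begin{thm}\label{thm:main}
Let $p\ge 11$ be prime, and let $\Q_{\{p\}}$ be the maximal extension of $\Q$ unramified outside $p$ and $\infty$. Then the homomorphism
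\[\Gal(\Qpbar/\Q_p)\longrightarrow\Gal(\Q_{\{p\}}/\Q)\]
is injective. Equivalently, $\Q_{\{p\}}$ is dense in $\Qpbar$.
\end{thm}
\begin{proof}
{\sl Step 1: $L=\Qpbar$.}
Let $\sigma\in G_L$. It fixes $\Fpbar$ and $\F_p((t))$ inside $\C_p^\flat$. Let $F\in\F_p[z]$ be monic of degree $d$ with non-zero derivative, and let $\gamma\in\C_p^\flat$ satisfy $F(\gamma)=t$. By Lemma \ref{lem:specialise}, for large $n$ we can write
\[F(z)-t^{1/p^n}\equiv\prod_{i=1}^d(z-y_i)\pmod\varpi,\]
with $y_i\in\cO_{\C_p^\flat}$ and $\sigma(y_i)\equiv y_i\pmod\varpi$. Raising the coefficients to the power $p^n$ and putting $z=\gamma$, we see that $|\gamma-y_i^{p^n}|\le|\varpi|^{p^n/d}$ for some $i$. Hence $|\sigma(\gamma)-\gamma|\le|\varpi|^{p^n/d}$ for all large $n$, and $\sigma(\gamma)=\gamma$.

A finite totally ramified separable extension of $\F_p((t))$ has the form $\F_p((y))$, where $t=F_0(y)$ for a power series $F_0$ with non-zero derivative. If $F$ is a monic polynomial which agrees with $F_0$ to sufficiently high order, then Hensel's lemma gives a uniformiser $\gamma$ of $\F_p((y))$ with $F(\gamma)=t$. So $\sigma$ fixes every such extension. Together with $\Fpbar$, these extensions generate the separable closure of $\F_p((t))$, as one sees by considering the fixed field of a lift of Frobenius. Thus $\sigma$ acts trivially on $\C_p^\flat$, and $\sigma=1$.

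\medskip{\sl Step 2: Removing $T$.}
Let $\mathcal N$ be the kernel of the homomorphism in the statement, and let $G_T$ be the wild inertia group. By Step 1 we have $\mathcal N\cap G_T=1$. Both subgroups are normal in $G_{\Q_p}$, so they commute.

Let $K/\Q_p$ be a finite Galois extension. Local class field theory gives a surjection $G_T\cap G_K\to 1+\mathfrak m_K$, under which conjugation by $G_{\Q_p}$ corresponds to the Galois action. So $\mathcal N$ acts trivially on $1+\mathfrak m_K$, and hence on $K$. As $K$ is arbitrary, $\mathcal N=1$.
\end{proof}

We record two consequences.

\begin{cor}
Let $p\ge 11$ be prime. Every finite extension $K$ of $\Q_p$ is a completion of a number field unramified outside $p$ and $\infty$. In particular, any ramification index and residue degree occur together at a place above $p$ of such a field.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main}, we may regard $G_{\Q_p}$ as a closed subgroup of $\Gal(\Q_{\{p\}}/\Q)$. Choose an open subgroup of the latter whose intersection with $G_{\Q_p}$ is $G_K$, and take its fixed field.
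\end{proof}

\begin{cor}
Let $p\ge 11$ be prime, let $K$ be a number field, and let $S$ be a set of places of $K$ containing all of those above $p$ and $\infty$. Let $K_S$ be the maximal extension of $K$ unramified outside $S$. Then $G_{K_v}\to\Gal(K_S/K)$ is injective for every place $v\mid p$.
\end{cor}
\begin{proof}
The field $K_S$ contains $\Q_{\{p\}}$.
\end{proof}

\begin{rem}\label{rem:small}
For $p=5$ and $p=7$ the Hasse invariant is a multiple of $I$ and of $J$ respectively, and \eqref{eq:H} gives $H=0$. So the restriction on $p$ is a real limitation of the family of section \ref{sec:family}. We do not know whether Theorem \ref{thm:main} holds for $p\le 7$.
\end{rem}

\end{document}
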